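# Groups interpretable in the free group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every group interpretable in a model $M$ of the theory of nonabelian free groups has a definable subgroup of finite index that is definably isomorphic to a product of copies of $M$ and of centralizers. For free groups, this settles a conjecture of Perin, Pillay, Sklinos and Tent and a problem of Guirardel and Perin. The main step is a separation-of-variables theorem for algebraic closure.

## 1. Introduction

Perin, Pillay, Sklinos and Tent [PPST, Conjecture 2] conjectured that a group interpretable in a model $M$ of the theory of a torsion-free hyperbolic group embeds definably in a power of $M$. Since all finite groups are interpretable, this must be read up to finite index. In 2025 Guirardel and Perin [GP, Problem 1.9] listed the classification of definable and interpretable groups as open, even over a free group $F$.

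The best previous results are the following.

- Proper definable subgroups of $F$ are cyclic (Kharlampovich–Myasnikov [KM2]; [PPST]).
- Abelian groups interpretable in $F$ are internal to centralizers, and no infinite field is interpretable (Sklinos [Sk2], after Byron–Sklinos [BS]).
- Over a torsion-free hyperbolic group, an irreducible variety with a group law given by word maps is a product of copies of the group and of centralizers (Guirardel–Perin [GP]).

We treat all interpretable groups, in all models of the theory of the free group.

**Theorem A.** *Let $M$ be elementarily equivalent to a nonabelian free group, and let $G$ be a group interpretable in $M$ with parameters. Then $G$ has a definable subgroup of finite index that is definably isomorphic to*
$$M^k\times C_M(c_1)\times\dots\times C_M(c_l)$$
*for some $k,l\ge0$ and $c_i\in M\setminus\{1\}$.*

In particular, a group interpretable in $F_n$ is virtually $F_n^k\times\mathbb Z^l$. An infinite definably simple group interpretable in $M$ is definably isomorphic to $M$. The theorem covers closed orientable surface groups of genus at least two. We do not treat hyperbolic groups that are not elementarily free.

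The main tool is also new.

**Theorem B.** *Let $M$ be a nonprincipal ultrapower of $F$ over $\mathbb N$. If the models $A,B\succ M$ are independent over $M$, then every group element algebraic over $A\cup B$ lies in the subgroup $\langle A,B\rangle$.*

We start from the idea behind Sklinos's proof [Sk1] that the free group does not have the finite cover property. Data taking finitely many values on a definable set are constant along a test sequence of its Diophantine envelope. They are therefore determined by one of boundedly many strictly solid families.

Sklinos uses this to count. We use it to locate, by showing that every such family over $A\cup B$ meets $\langle A,B\rangle$ (§§3–4). Sela's duo limit groups [Se8] give a related separation of variables for generic points of towers, whereas we need arbitrary types. Normal forms in $\langle A,B\rangle$ then turn a group law into homomorphisms (§§5–8).

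## 2. Conventions and quoted results

Let $F$ be free on $\mathbf e_1,\mathbf e_2$, and let $\mathbb M\succ F$ be a monster model. We compute $\operatorname{acl}$ and $\operatorname{dcl}$ in $\mathbb M^{eq}$ and call elements of $\mathbb M$ *real*. We use basic stability theory and stable group theory [Pi, Po2].

A *centralizer* is a group $C=C(c)\le\mathbb M$ with $c\neq1$. We write $[C]$ for its conjugacy class, $C^{[d]}$ for its subgroup of $d$-th powers, and $C_A(c)=C(c)\cap A$. By transfer from $F$, centralizers are torsion-free, abelian and malnormal, and $C/C^{[d]}$ is cyclic of order $d$ for $d\ge 1$. *Diophantine* means positive existential over $F$.

**Fact 2.1.**

(a) [Se8] The theory is stable. Every Diophantine formula $\delta$ is an equation: there is no infinite sequence $(a_i,b_i)$ with $\delta(a_i,b_j)$ for $i<j$ and $\neg\delta(a_i,b_i)$ for all $i$.

(b) [Sk1; see also Sk2, §3.1] The theory does not have the finite cover property (nfcp).

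(c) [Se6, KM1] $F\prec F*\langle x\rangle\prec F*\langle x,y\rangle$.

(d) [KM2, PPST] Proper definable subgroups of $\mathbb M$ are abelian. By stability, so are proper type-definable subgroups.

(e) [BS, Corollary 6.28] Every definable subset of $C_F(c)$ is definable in the pure group $C_F(c)$.

(f) [Le] For each $n\geq 2$ there is a word $W_n$ that vanishes exactly on commuting $n$-tuples, such that $W_n(u)=W_n(u')\ne1$ implies that $u,u'$ are simultaneously conjugate.

By (e), a definable subset of $C_F(c)$ is finite or has finitely many translates covering $C_F(c)$. By nfcp, both numbers are bounded in definable families. So every infinite definable subset of a centralizer in $\mathbb M$ is generic in it, and **centralizers have $U$-rank one**.

Let $S=\langle F,x,u\mid\Sigma(u,x)\rangle$ be a rigid or solid limit group relative to $\langle F,x\rangle$; see [Se3] or [Sk1, §4.2]. Call a solution of $\Sigma(u,c)=1$ *good* if it is rigid or strictly solid. We need only two features of the definitions. Failure to be good is a Diophantine condition $\beta(u,x)$. Lying in the same family is given by a Diophantine equivalence relation $E(u,u',x)$ on solutions, which is equality in the rigid case. A *family over $c$* is an $E$-class containing a good solution. These notions make sense in every model.

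**Fact 2.2** [Se3, Theorems 1.2, 1.7, 2.5, 2.9]. *There are $r,\nu$, depending only on $S$, such that for every tuple $c$ in $F$:*

(a) *there are at most $r$ families over $c$;*

(b) *each family contains a good solution whose entries are products of at most $\nu$ subwords of the words $c_i^{\pm1},\mathbf e_j^{\pm1}$.*

Part (b) is Sela's covering property for rigid solutions and for shortest members of strictly solid families. In the Cayley tree of $F$, the image of the unit ball of $S$ is covered by the images of the parameter and coefficient edges in a ball of fixed radius.

**Fact 2.3** (envelopes; [Se9, Theorem 1.5], in the form of [Sk1, §7]). *To a formula $\varphi(y,x)$ over $F$ one can associate finitely many graded towers $\mathcal G\supseteq\langle F,x,y\rangle$. Each has a retraction $\rho$ onto a rigid or solid group $S\supseteq\langle F,x\rangle$, and a finite set of elements called pegs. If $c$ is in $F$ and $\varphi(F,c)\neq\emptyset$, then for one such $\mathcal G$ there are a family $\mathcal F$ over $c$, a tower $T$ over $F$, and an $F$-homomorphism $\pi:\mathcal G\to T$ with $\pi(x)=c$, such that:*

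(a) *up to conjugacy, each abelian flat of $T$ is glued along the centralizer of the image of a peg;*

(b) *some test sequence $(h_n)$ of $T$ satisfies $\varphi(h_n\pi(y),c)$ for all $n$;*

(c) *$s\circ\rho$ factors through $\pi$ for every $s\in\mathcal F$.*

**Fact 2.4.** *Let $(h_n)$ be a test sequence of a tower $T$ over $F$.*

(a) [Sk1, §6] *If $g\in T$ and infinitely many $h_n(g)$ lie in one conjugacy class, then $g$ is conjugate into $F$.*

(b) [Se2, Theorem 1.18 and its proof; BS, §6] *Suppose a finite system of equations over $T$ becomes solvable in $F$ under infinitely many $h_n$. Then it is solvable in a closure $T'\supseteq T$ to which infinitely many of these $h_n$ extend. Here a closure is a tower obtained by enlarging the abelian flats by finite index.*

Finally, we need the corrected list of basic imaginaries. An *object* is either a real element or a triple $(C,C',O)$. Here $C,C'$ are centralizers, and $O$ is an orbit of a group $\Lambda\le C\times C'$ acting by $(t,t')\cdot u=tut'$, where either $\Lambda=C^{[m]}\times C'^{[n]}$, or $C=C'$ and $\Lambda=\{(t^m,t^n):t\in C\}$. This includes centralizers, cosets, double cosets and bilateral translates. A *basic imaginary* is a finite tuple of objects up to simultaneous conjugation. Appending $\mathbf e_1,\mathbf e_2$ covers tuples not taken up to conjugation.

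**Fact 2.5** [Se9, Theorem 4.4; Sk2, §3.1]. *For each imaginary $e$ there is a finite tuple $e'$ of basic imaginaries with $e\in\operatorname{dcl}(Fe')$ and $e'\in\operatorname{acl}(Fe)$.*

## 3. Tame words

Let $F^*$ be a nonprincipal ultrapower of $F$ over $\mathbb N$. Its elements are reduced words of hyperfinite length; those outside $F$ are *long*. A *factor* of a tuple is an internal subword of an entry or of its inverse. A *point* is a position in an entry, between two letters or at an end.

An *attractor* is a finite set of points such that every factor, or its inverse, has an occurrence containing one of these points, possibly as an endpoint. A tuple is *tame* if it is part of a finite tuple that has an attractor.

The next proof combines an argument of Plandowski and Rytter [PR] with Merzlyakov's markers [Me].

**Lemma 3.1.** *Let $v$ in $F^*$ solve a finite system $\Sigma_0$ over $F$, and let $\Delta$ be a finite set of Diophantine formulas. There is a tame solution $v'$ of $\Sigma_0$ such that $\delta(v',e)$ implies $\delta(v,e)$ for all $\delta\in\Delta$ and all $e$ in $F$.*

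*Proof.* A product $XY=Z$ of reduced words has the form $X\equiv X'D$, $Y\equiv D^{-1}Y'$, $Z\equiv X'Y'$, where $\equiv$ is equality letter by letter. So any solution of a finite system extends to a tuple satisfying *graphical relations* that imply the system. These have the forms $X\equiv YZ$, $X\equiv Y^{-1}$, and $X\equiv$ a letter or the empty word. Their number is bounded in terms of the system. The *cut* of a relation $X\equiv YZ$ is the point of $X$ between $Y$ and $Z$. Extend $v$ in this way.

*Step 1.* Allow new letters. Consider tuples $V$ satisfying the same graphical relations, together with a substitution $\pi$ of nonempty words for the new letters such that $\pi(V)\equiv v$. Working internally, choose $V$ of least total length. It is reduced.

Let $h$ be a factor of $V$ that is not a power of a letter. We claim that some occurrence of $h^{\pm1}$ has a cut in its interior. Otherwise, replace the first two letters of each occurrence of $h$ by one new letter, and do the corresponding thing for $h^{-1}$. These two-letter blocks are disjoint, because $V$ is reduced and $h$ does not have period one. The graphical relations persist, contradicting minimality.

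It follows that $V$ uses finitely many letters. Add to the cuts, for each letter, the point following the first letter of a longest power of it. This gives an attractor in which every factor of length at least two has, up to inversion, an occurrence with an attractor point in its interior.

*Step 2.* Choose an integer $D$ exceeding the number of cuts needed for any system occurring in a disjunct of a formula in $\Delta$. For each new letter $x$, put
$$\iota(x)=\alpha_x\,\mu_{x,1}\cdots\mu_{x,D}\,\omega_x,\qquad \mu_{x,j}=\mathbf e_2\mathbf e_1^{n_{x,j}}\mathbf e_2 .$$
The exponents are distinct, infinite, and larger than the total length of $v$ plus $4$. The words $\alpha_x,\omega_x$ have length at most two, and are chosen so that $\iota(x)$ is reduced with the same first and last letters as $\pi(x)$.

Then $v'=\iota(V)$ is reduced and solves $\Sigma_0$. The markers $\mu_{x,j}^{\pm1}$ occur in it only where displayed. To obtain an attractor for $v'$, take the images of the attractor points of $V$. Add the endpoints of the maximal one-letter blocks in one copy of each $\iota(x)^{\pm1}$.

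*Step 3.* Suppose $\delta(v',e)$ holds, and extend $(v',e)$ and a witness to a solution of graphical relations. A cut is interior to at most one occurrence of a marker. So for each $x$ some marker $\mu_{x,j}^{\pm1}$ has no occurrence with a cut in its interior.

In every occurrence of this marker, replace the block $\mathbf e_1^{\pm n_{x,j}}$ by $z_x^{\pm1}$. Here $z_x\in F^*$ is chosen so that $\iota(x)$ becomes equal to $\pi(x)$ in the group. The graphical relations persist, although the words may become unreduced. The finite words $e$ are unchanged, and $v'$ becomes $v$. Hence $\delta(v,e)$. ∎

For the rest of this section, fix a tuple $b$ with an attractor $\Xi$. For points $P,Q$ of one entry, let $[P,Q]\in F^*$ be the word read from $P$ to $Q$. A *galaxy* is a class of points at finite distance from each other. The *picture* of $P$ is
$$L_P=\{[P,Q]:Q\text{ lies in the galaxy of }P\}.$$
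It is a segment, ray or line through $1$ in the Cayley tree of $F$.

*Leaves* are $F$-translates of pictures. A leaf is *singular* if it is not a line or shares an end with another leaf. An end of the tree is *periodic* if its stabilizer is nontrivial. A *run* is a maximal long segment of an entry with a finite period. Runs with a long overlap coincide.

**Lemma 3.2.** (a) *Runs have only finitely many lengths.* (b) *A leaf with a periodic end is singular.* (c) *There are finitely many $F$-orbits of singular leaves.*

*Proof.* (a) Finitely many runs contain an endpoint of an entry. Extend any other run by one letter on each side. The resulting factor has an occurrence meeting $\Xi$. So a run of the same length passes within distance one of $\Xi$, and there are at most $2|\Xi|$ such runs.

(b) By overspill, a periodic ray in a galaxy lies in a run. An interior galaxy of this run shows that the corresponding axis is a leaf. The galaxies of the two endpoints give other leaves sharing its two ends.

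(c) The leaves that are lines have at most $2|\Xi|(\ell+1)$ subwords of length $\ell$, and each such subword extends to the left. Suppose $t$ infinite words can each be read along these lines after two different letters. Then the number of subwords grows by at least $t$ at every large length, so $t\le2|\Xi|$. Thus there are finitely many orbits of pairs $(v,\xi)$ such that two line leaves with end $\xi$ merge at the vertex $v$.

There are also finitely many orbits of leaves that are not lines. Hence the ends shared by two leaves fall into finitely many orbits. For such an end $\xi$, the union of the line leaves ending at $\xi$ is a locally finite tree with finitely many $\operatorname{Stab}(\xi)$-orbits of branch vertices. Since $\operatorname{Stab}(\xi)$ is trivial or cyclic, this tree contains finitely many orbits of lines ending at $\xi$. ∎

In each orbit of leaves choose a *normal* representative containing $1$. Choose an additive map $\lambda:\mathbb Z^*\to\mathbb R$ with $\lambda(1)=1$; it exists because $\mathbb R$ is divisible.

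In each galaxy, *mark* a point whose picture is normal. This point is unique unless the picture is an axis. In that case the galaxy lies in a run, and the candidates are evenly spaced at some finite distance $\ell$. Mark the one whose distance $d$ from the left endpoint of the run satisfies $0\le\lambda(d)<\ell$. We obtain:

**(M)** *The numbers $\lambda(d(P,Y))$ are uniformly bounded, where $Y$ is an endpoint of a run and $P$ is a marked point whose galaxy meets that run in an infinite set.*

For one endpoint, this holds by construction if $L_P$ is an axis. Otherwise the galaxy contains an endpoint, whose distance from $P$ can be read from $L_P$, one of finitely many normal singular leaves. Lemma 3.2(a) then handles the other endpoint.

A *marked factor* is a word $[P,Q]$ with $P,Q$ marked. It is trivial or long. Every factor of $b$ lies in $FsF$ for some marked factor $s$.

For long $g$, let $\operatorname{dir}(g)\in\partial F$ be the end given by its finite prefixes. For long $s,s'$ and $m\in F$, the junction $sms'$ is *reduced* if $\operatorname{dir}(s^{-1})\ne m\operatorname{dir}(s')$. Only finite cancellation occurs at a reduced junction.

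**Lemma 3.3.** *For every word $W(g,m)$ over $F$ there is a finite collection $\mathcal Y$ of subsets of $F^{|m|}$ with the following property. If $s$ is a tuple of marked factors, $m$ is in $F$, and $W(s,m)=1$, then some $Y\in\mathcal Y$ contains $m$ and satisfies $W(s,m')=1$ for all $m'\in Y$.*

*Proof.* We first find a finite list of rewriting rules.

*Claim.* There is a finite list of quadruples $(c,f,c_1,f_1)$ in $F$ with the following property. Given an unreduced junction $sms'$ of long marked factors, there are a quadruple in the list and $k\in\mathbb Z$ with $m=c^kf$, a marked prefix $s_1$ of $s$, and a marked suffix $s_1'$ of $s'$, such that
$$s\,c^df\,s'=s_1\,c_1^df_1\,s_1'\qquad\text{for all }d\in\mathbb Z.\tag{1}$$
Moreover, $s_1=1$, or $s_1'=1$, or the right-hand junction is reduced for $d=k$.

Write $s^{-1}=[P,Q]$ and $s'=[P',Q']$. In the Cayley tree of $F^*$, the segments from $1$ to $s^{-1}$ and from $m$ to $ms'$ have a long intersection $I$. It starts at finite distance from $1$ in the direction $\xi=\operatorname{dir}(s^{-1})$. Its far endpoint corresponds to a point between $P$ and $Q$, and to a point between $P'$ and $Q'$. Let $R,R'$ be the marked points in their galaxies. Put
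$$g=[P,R],\quad g'=[P',R'],\quad s_1=[Q,R],\quad s_1'=[R',Q'],\quad m_1=g^{-1}mg'\in F.$$
Then $sms'=s_1m_1s_1'$, and the new junction is reduced if $s_1,s_1'$ are both long.

The leaves $L_P$ and $mL_{P'}$ share the end $\xi$. If $L_P$ is nonsingular, they coincide, so $m=1$ by normality and Lemma 3.2(b). Otherwise both are singular, and there are finitely many possibilities for $\xi$ and $m^{-1}\xi$. In either case $m=c^kf$, where $\langle c\rangle=\operatorname{Stab}(\xi)$ and $(c,f)$ comes from a finite list. The same argument at the other end of $I$ applies to $m_1$.

*Case 1: $I$ has no finite period, even after finite initial and terminal segments are deleted.* If $c\ne1$, the initial part of $I$ lies in a run of each of the two entries. These runs end at a common vertex $y$ of $I$. By (M), the standard integer $|y|-|m^{-1}y|$ has bounded $\lambda$-value, so it is bounded. Up to a bounded error, it is $\pm k$ times the translation length of $c$. Hence $m$ lies in a finite set. By symmetry so does $m_1$, and we use the quadruple $(1,m,1,m_1)$.

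*Case 2: up to finite segments, $I$ lies on the axis of $c\neq 1$.* Then $c_1=g^{-1}cg$ generates the stabilizer of a periodic end of $L_R$, so it comes from a finite list. Put $f_1=g^{-1}fg'=c_1^{-k}m_1\in F$. Identity (1) holds, and it remains to bound $|f_1|$.

Since $L_R,L_{R'}$ are normal and singular, $g$ and $mg'$ lie at bounded distance from the axis of $c$. So does $fg'=c^{-k}mg'$. Both $g$ and $fg'$ lie infinitely far out in the direction $\xi$. By (M), $\lambda(|g|)$ and $\lambda(|g'|)$ are bounded, so the standard integer $|fg'|-|g|$ is bounded. Therefore $|f_1|=d(g,fg')$ is bounded. This proves the claim.

Now write $W(s,m)=m_0s_1m_1\cdots s_nm_n$, omitting trivial marked factors. If the product is $1$ and $n\geq1$, some junction is unreduced. Apply the claim there. Either $n$ decreases, or that junction becomes reduced while the others keep their status. After a number of steps bounded in terms of $W$, only an equation in $F$ remains.

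Record which factors vanish and which rule is used at which position. There are finitely many records. Each defines a set $Y$, consisting of the $m'$ for which every step meets an element of the prescribed coset $\langle c\rangle f$ and the final equation holds. By (1), the same derivation gives $W(s,m')=1$ for all $m'\in Y$. ∎

## 4. Separation of variables

Fix $S,r,\nu$ as in Fact 2.2, and split the parameter tuple into two parts $(a,b)$. Let $w^1(g,m),\dots,w^r(g,m)$ be tuples of length $|u|$ whose entries are words $m_0g_1m_1\cdots g_\nu m_\nu$ in disjoint variables. Let $\theta(g,m,a,b)$ say that every family over $(a,b)$ contains one of the $w^j(g,m)$. For $g,b$ in $F^*$, put
$$X(g,b)=\{a\text{ in }F:\ F^*\models\theta(g,m,a,b)\text{ for some }m\text{ in }F\}.$$
By uniform definability of types, there is one formula $\eta$ such that each $X(g,b)$ equals $\eta(F,e)$ for some $e$ in $F$.

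**Proposition 4.1.** *For every $b$ in $F^*$ and every type $p(a)\in S(F)$, there is $g$ in $F^*$ with $X(g,b)\in p$.*

*Proof.* Suppose first that $b$ is tame, and mark a tuple with an attractor containing it. Extend $p$ to an ultrafilter $\mathcal U$ on $F^{|a|}$.

For $\mathcal U$-most $a$, the number of families over $(a,b)$ is a constant $r'\le r$. Fact 2.2(b) transfers to $F^*$. It gives tuples $s(a)$ of marked factors and $m(a)$ in $F$ such that the $w^j(s(a),m(a))$, $j\le r'$, are good and pairwise inequivalent.

Write each entry of $b$ as an element of $FsF$ with $s$ marked, and apply Lemma 3.3 to the equations $\Sigma(w^j,a,b)=1$. We obtain $X\in\mathcal U$ such that $w^j(s(a_0),m(a))$ solves $\Sigma(u,a,b)=1$ for all $a_0,a\in X$ and $j\le r'$.

Let $\delta(g,b;m,a)$ be the Diophantine formula saying that one of $w^1,\dots,w^{r'}$ satisfies $\beta$, or that two of them are equivalent. It fails at $(s(a),b;m(a),a)$. Suppose that for every $a_0\in X$ it held at $(s(a_0),b;m(a),a)$ for $\mathcal U$-most $a$. We could then choose inductively a sequence contradicting Fact 2.1(a).

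So for some $a_0$ and $\mathcal U$-most $a$ we have $r'$ inequivalent good solutions. They represent all the families, and $g=s(a_0)$ works.

Now let $b$ be arbitrary. By stability, there are $a_1,\dots,a_{2k+1}$ in $F$ such that an instance of $\eta$ over $F$ belongs to $p$ exactly when a majority of the $a_i$ satisfy it. Choose good representatives $u_{ij}$ in $F^*$ of all families over $(a_i,b)$.

Apply Lemma 3.1 to $v=(b,(u_{ij}))$ and the equations $\Sigma(u_{ij},a_i,b)=1$. Let $\Delta$ consist of the formulas $\beta(u_{ij},a_i,b)$ and, for all sets $J$ of indices and all functions $\tau$, the formulas
$$\exists g\ \bigwedge_{i\in J}\bigwedge_j E\bigl(u_{ij},\,w^{\tau(i,j)}(g,m_i),\,a_i,b\bigr),\tag{2}$$
with the $m_i$ as parameter variables. We get a tame solution $(b',(u'_{ij}))$ in which every $u'_{ij}$ is good.

By the tame case, $X(g',b')\in p$ for some $g'$. So (2) holds at $(b',(u'_{ij}))$ for a majority set $J$, some $\tau$, and some $m_i$ in $F$. Hence (2) holds at $v$. For a witness $g$, the set $X(g,b)$ contains $a_i$ for all $i\in J$, so it belongs to $p$. ∎

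From now on, $(N,M)$ is a nonprincipal ultrapower over $\mathbb N$ of the pair $(F^*,F)$. **Independence and genericity are over $M$ unless stated otherwise, and all models contain $M$.**

Following Poizat [Po1], we note that *$N$ realizes every type $q\in S(M)$ in finitely many variables*. Indeed, $q$ is definable, so it is expressed in the pair by countably many conditions
$$\forall y\in M\ \bigl(\varphi(x,y)\leftrightarrow d_\varphi(y,e_\varphi)\bigr).$$
For finitely many $\varphi$, nfcp gives $k$ such that $k$-consistency of such a scheme implies consistency. So $(F^*,F)$ satisfies the sentence saying that the scheme is realized for all parameters from the small model that make it $k$-consistent. This sentence passes to $(N,M)$, and $\omega_1$-saturation of this pair gives a realization of $q$.

**Proposition 4.2.** *Let $A,B$ be independent models, with $a$ in $A$ and $b$ in $B$. Every family over $(a,b)$ in $\mathbb M$ meets $\langle A,B\rangle$.*

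*Proof.* Proposition 4.1 gives a first-order property of the pair $(F^*,F)$: for all $a,b$ there are $g$, and $e$ in the small model, such that $\eta(a,e)$ holds and $\eta(\cdot,e)$ defines $X(g,b)$ in the small model. Apply this in $(N,M)$ to realizations of $\operatorname{tp}(a/M)$ and $\operatorname{tp}(b/M)$.

We obtain $g$ in $\mathbb M$ such that $\exists m\,\zeta(m,a)$ holds, where $\zeta$ is the $\theta$-definition of $\operatorname{tp}(gb/M)$. We may choose $g$ independent from $A$ over $B$. Take $m$ in $A$ with $\zeta(m,a)$. Then $\theta(g,m,a,b)$ holds. Since $\operatorname{tp}(g/AB)$ is finitely satisfiable in $B$, we can replace $g$ by a tuple in $B$. ∎

We now apply the envelope argument of [Sk1]. Part (c) below is Theorem B.

**Theorem 4.3.** *Let $A,B$ be independent models and $\Pi=\langle A,B\rangle$.*

(a) *A finite system of equations over $\Pi$ that is solvable in $\mathbb M$ is solvable in $\Pi$.*

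(b) *Every simultaneous conjugacy class of real tuples in $\operatorname{acl}(AB)$ has a representative in $\Pi$.*

(c) *Every real element of $\operatorname{acl}(AB)$ lies in $\Pi$.*

(d) *If $[C]\in\operatorname{acl}(AB)$, then $C$ is conjugate to the centralizer of an element of $\Pi$.*

*Proof.* Let $e(y,x)$ be the tuple of conjugacy classes of finitely many words in $y,x$ over $F$. We claim that if $c$ is in $A\cup B$ and $e(u,c)\in\operatorname{acl}(Fc)$, then $e(u,c)=e(u',c)$ for some $u'$ in $\Pi$.

Choose $\psi\in\operatorname{tp}(u,c/F)$ such that $e(\cdot,c)$ takes finitely many values, say $n$, on $\psi(\cdot,c)$. Let $\varphi(y_1,\dots,y_n,x)$ say that the $e(y_i,x)$ are exactly the values of $e(\cdot,x)$ on $\psi(\cdot,x)$.

Suppose $c'$ is in $F$ and $\varphi(F,c')\ne\emptyset$, and apply Fact 2.3. Along a subsequence of the test sequence, all the $e(y_i,c')$ are constant. By Facts 2.4(a) and 2.3(c), they take the same values at $s\circ\rho$ for every $s\in\mathcal F$. So $F$ satisfies the following first-order statement:

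> If $\varphi(\cdot,x)$ is nonempty, then for one of the finitely many $\mathcal G$ there is a family over $x$ all of whose members $s$ satisfy $\varphi(s\rho(y_1),\dots,s\rho(y_n),x)$.

Apply this in $\mathbb M$ to $c$, and choose $s$ with values in $\Pi$ by Proposition 4.2. This proves the claim.

For (a), apply the claim to the words of the system. For (b), use the word of Fact 2.1(f) if the tuple does not commute. If it commutes, use its entries and their commutators, together with malnormality.

For (c), let $u$ be real and algebraic. By (b), $\Pi$ contains a conjugate of $(u,\mathbf e_1,\mathbf e_2)$. The conjugator is determined by the last two entries, so it lies in $\Pi$ by (a).

For (d), repeat the proof of the claim with $e(y)=[C(y)]$. Along a subsequence, $h_n\pi(y_i)$ is now a nontrivial element conjugate into a fixed $C_F(c_0)$. By Fact 2.4(b), $\pi(y_i)$ is conjugate into the centralizer of $c_0$ in a closure $T'$. As we ascend $T'$, this centralizer remains $C_F(c_0)$ until an abelian flat is glued along a conjugate of it.

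Hence there is an element $p_i$, either $y_i$ or a peg, such that $\pi(p_i)$ is conjugate in $T'$ to a nontrivial element of $C_F(c_0)$. By Fact 2.4(a), the same is true in $T$. Use $s\rho(p_i)$ in place of $s\rho(y_i)$. There are finitely many choices for the $p_i$, so the statement is still first-order. ∎

## 5. The group generated by two independent models

Put $\mathcal C=\bigcup_{c\in M\setminus\{1\}}C(c)$. The relation $\operatorname{dir}(g)=\operatorname{dir}(h)$ on $F^*\setminus F$ induces an equivalence relation $\approx$ on $N\setminus M$. We call its classes *directions*. The group $M$ acts on them on the left, and $gm\approx g$ for $m\in M$. The following properties are immediate in the Cayley tree, and pass to $(N,M)$ by Łoś's theorem.

- **(D1)** If $k\ge1$, $g_j\in N\setminus M$, $m_j\in M$, and $g_j^{-1}\not\approx m_jg_{j+1}$ for $1\le j<k$, then $m_0g_1m_1\cdots g_km_k$ lies outside $M$ and has the direction of $m_0g_1$.
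- **(D2)** The stabilizer of a direction is trivial or of the form $C_M(c)$. Each $c\in M\setminus\{1\}$ fixes exactly two directions, namely those of the elements of $C_N(c)\setminus M$.
- **(D3)** If $c\in M\setminus\{1\}$ fixes the direction of $g$, then $g=th$ with $t\in C_N(c)$, where either $h\in M$, or $h^{-1}\approx g^{-1}$ and $c$ does not fix the direction of $h$.

For (D3), take a power $t$ of $c$ at finite distance from the projection of $g$ to the axis of $c$.

**Lemma 5.1.** *Let $A,B$ be independent models, with $B$ being $|M|^+$-saturated. Then $\Pi=\langle A,B\rangle$ is the quotient of $A*_MB$ by the relations $[C_A(c),C_B(c)]=1$, for $c\in M\setminus\{1\}$. Moreover, $C_\Pi(c)=C_A(c)C_B(c)$ for such $c$.*

*Proof.* Any finite tuple of $B$ can be copied over $M$ into $N$, and finitely many further elements can be copied back. By stationarity we may therefore work with $B=N$.

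The type of $A$ over $N$ is finitely satisfiable in $M$. So we can represent the elements $a\in A$ by families $(a(i))$ in $M$ modulo an ultrafilter, preserving all formulas over $N$. Call a junction $gag'$ *reduced* if $g^{-1}\not\approx a(i)g'$ for almost all $i$. Call $a_0g_1a_1\cdots g_ka_k$ reduced if all $g_j\in N\setminus M$ and all junctions are reduced. By (D1), a reduced word with $k\geq1$ is nontrivial.

We show that the stated relations bring every word to reduced form. Absorb syllables $g_j\in M$, and consider the first unreduced junction $gag'$. Almost all $a(i)$ lie in one coset of the stabilizer of the direction of $g^{-1}$. If $a\in M$, merge the syllables, decreasing $k$.

Otherwise $a=\tau f$, with $f\in M$ and $\tau\in C_A(c)\setminus M$, where $c$ fixes that direction. Write $g^{-1}=th$ by (D3). The relations give
$$gag'=h^{-1}\,\tau\,(t^{-1}fg').$$
If an outer syllable lies in $M$, then $k$ decreases. If not, the earlier junctions remain reduced. The new junction is also reduced: by (D2), at most one element of $C_M(c)$ carries the direction of $t^{-1}fg'$ to that of $h$, and $\tau(i)$ is not almost constant. So the process terminates, proving the presentation.

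Suppose a reduced word $w$ with $k\ge1$ commutes with $c$. By (D1) and (D2), $a_0=\tau f$, where $\tau\in C_A(c)$, $f\in M$, and $c$ fixes the direction of $fg_1$. Write $fg_1=th$ by (D3). Then $(\tau t)^{-1}w=ha_1g_2\cdots$ commutes with $c$. By (D1) and (D2), this forces $h\in M$. Induction on $k$ finishes the proof. ∎

Let $Z_A=\langle A\cap\mathcal C\rangle$, $Z_B=\langle B\cap\mathcal C\rangle$ and $Z=\langle Z_A,Z_B\rangle$. The relations of Lemma 5.1 hold in $Z$, so
$$\Pi=A*_{Z_A}Z*_{Z_B}B.$$
Let $\mathcal T$ be the Bass–Serre tree, with base vertices $o_A,o,o_B$ stabilized by $A,Z,B$.

**Lemma 5.2.** *In this setting, for $1\ne w\in\Pi$, either $C_\Pi(w)$ is cyclic or $C(w)$ is conjugate to the centralizer of an element of $A\cup B$.*

*Proof.* First, $\langle\mathcal C\rangle$ is the star of groups obtained from $M$ by amalgamating $C(c)$ along $C_M(c)$, once for each conjugacy class of centralizers. To see this, copy a reduced word $m_0t_1m_1\cdots t_km_k$, with $t_j\in C(c_j)\setminus M$, into $N$. The directions of $t_j^{-1}$ and $m_jt_{j+1}$ are fixed by the noncommuting elements $c_j$ and $m_jc_{j+1}m_j^{-1}$. They differ by (D2), so the word is nontrivial by (D1).

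Suppose the second alternative fails. Then no nontrivial element of the abelian group $C_\Pi(w)$ fixes a vertex of type $A$ or $B$, or an edge, of $\mathcal T$. So this group either acts freely on $\mathcal T$ or is conjugate into $Z$. In the latter case it acts freely on the tree of $\langle\mathcal C\rangle$. In both cases it is cyclic. ∎

For a finite imaginary tuple $x$, write $K_x=\operatorname{acl}(Mx)$, and let $\Gamma_x$ be its group of real elements. We repeatedly use two principles.

**(Coheir)** *If $D\supseteq M$ is independent from $z$, every $K_z$-definable set that meets $\operatorname{acl}(Dz)$ meets $K_z$.* This holds because $\operatorname{tp}(D/K_z)$ is finitely satisfiable in $M$.

For the second, let $A,B$ be independent models, with $B$ saturated of cardinality greater than $|M|$, and let $y$ be in $B^{eq}$. By stationarity, each $\sigma\in\operatorname{Aut}(B/K_y)$ extends to an elementary map fixing $\operatorname{acl}(Ay)$. It therefore acts on $\Pi$ and on $\mathcal T$, fixing the base vertices.

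**(Orbit)** *If the orbit of $f\in\operatorname{dcl}(AB)$ under these maps lies in $\operatorname{acl}(Ag)$ for one finite tuple $g$ in $B$, then $f\in\operatorname{acl}(Ay)$.*

Indeed, enlarge $g$ so that $f\in\operatorname{dcl}(Ag)$, and choose $\sigma(g)$ independent from $g$ over $K_y$. Then $\sigma(f)$ is algebraic over $Ag$ and independent from $g$ over $Ay$. So $\sigma(f)$, and hence $f$, lies in $\operatorname{acl}(Ay)$.

Fix $\kappa>|M|$ in which there are saturated models. For independent $x,y$, an *adapted pair* consists of independent saturated models $A,B$ of size $\kappa$, with $x$ in $A^{eq}$ and $y$ in $B^{eq}$. By uniqueness of saturated models and stationarity, any two adapted pairs are conjugate over $\operatorname{acl}(M,x,y)$.

**Lemma 5.3.** *Let $x,y$ be independent and $c\in M\setminus\{1\}$. Every $t\in C(c)\cap K_{x,y}$ is a product $t_1t_2$, with $t_1\in C(c)\cap K_x$ and $t_2\in C(c)\cap K_y$.*

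*Proof.* Take an adapted pair. Theorem 4.3 and Lemma 5.1 give $t=t_1t_2$, with $t_1\in C_A(c)$ and $t_2\in C_B(c)$. Then $t_2\in\operatorname{acl}(Ay)\cap B\subseteq K_y$, and symmetrically $t_1\in K_x$. ∎

**Lemma 5.4.** *Let $d$ be a finite tuple in $\mathcal C$ and $e\in K_d$. Every formula over $Me$ satisfied by $d$ is satisfied by a tuple in $K_e\cap\mathcal C$.*

*Proof.* Centralizers have $U$-rank one, so algebraic closure over $M$ is a pregeometry on $\mathcal C$. It is modular. Indeed, suppose $t$ is in the closure of two finite tuples. Shrink the second to a basis over the first. Lemma 5.3 then writes $t$ as a product of one element from each closure, which is the usual criterion for modularity.

Take a conjugate $d'$ of $d$ over $K_e$, independent from $d$ over $K_e$. Let $t$ be a basis of $K_d\cap K_{d'}\cap\mathcal C$. Then $t$ lies in $K_e$. By modularity, $d,d'$ are independent over $Mt$, so $e\in K_t$.

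A basis $d_0$ of $d$ over $Mt$ is therefore independent from $e$, and $d$ lies in $\operatorname{acl}(Md_0e)$. Apply (Coheir). ∎

## 6. Generic elements have real coordinates

Throughout §§6–7, $H$ is a connected group, type-definable over $M$ in $\mathbb M^{eq}$.

**Proposition 6.1.** *If $z$ is generic in $H$, then $K_z=\operatorname{dcl}(\Gamma_z)$.*

*Proof.* Write $K=K_z$ and $z=xy$, with $x,y$ independent generics. Take an adapted pair $A,B$. The element $z$ is independent from $A$ and from $B$, so
$$K\subseteq\operatorname{acl}(AB),\qquad K\cap A^{eq}=K\cap B^{eq}=M^{eq},\qquad \operatorname{acl}(Ay)=\operatorname{acl}(Az).$$
Below, $\sigma$ ranges over the maps in (Orbit), all of which fix $K$. The roles of $A$ and $B$ may be exchanged.

*Step 1. If $[C]\in K$ and $d\ge1$, every coset of $C^{[d]}$ in $C$ contains a nontrivial element whose conjugacy class lies in $K$.*

If $[C]\in M^{eq}$, this holds because $M$ is a model. Otherwise, by Theorem 4.3(d) and Lemma 5.2, we may assume $C\cap\Pi=\langle w\rangle\neq1$. By Theorem 4.3(c), $w$ has no proper root in $\mathbb M$, so it generates $C/C^{[d]}$.

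By Theorem 4.3(a), each $\sigma(w)$ is conjugate in $\Pi$ to a generator of $C\cap\Pi$. So the class of $w$ lies in $\operatorname{acl}(Az)$ by (Orbit). By (Coheir), $K$ contains the class of a nontrivial element of $C$ generating $C/C^{[d]}$. Take its powers.

*Step 2. Every simultaneous conjugacy class of real tuples in $K$ has a representative in $\Gamma_z$.*

Choose a representative $u$ in $\Pi$. If $\langle u\rangle$ is conjugate into $A$ or $B$, the class lies in $M^{eq}$. If it is conjugate into $Z$, apply Lemma 5.4.

Otherwise some word $w(u)$ is hyperbolic in $\mathcal T$. After conjugating, and exchanging $A,B$ if necessary, its axis contains $o_A$. Choose a finite tuple $g$ in $B$ such that $\langle A,g\rangle$ contains $u$, and all type $A$ vertices of the axis lie in the $\langle A,g\rangle$-orbit of $o_A$.

By Theorem 4.3(a), $\sigma(u)=\gamma u\gamma^{-1}$ for some $\gamma\in\Pi$. Since $\sigma$ fixes $o_A$, the vertex $\gamma^{-1}o_A$ is on the axis of $w(u)$. Hence $\gamma\in\langle A,g\rangle$. Now (Orbit) puts $u$ in $\operatorname{acl}(Az)$, and (Coheir) applies.

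*Step 3. Nontrivial elements $c,c'\in\Gamma_z$ that are conjugate in $\mathbb M$ are conjugate in $\Gamma_z$.*

By (Coheir), it suffices to find a conjugator in $\operatorname{acl}(Az)$ or $\operatorname{acl}(Bz)$. Choose $u\in\Pi$ with $ucu^{-1}=c'$. Its orbit lies in $uC_\Pi(c)$, so (Orbit) applies if $C_\Pi(c)$ is cyclic.

Otherwise $C(c)$ and $C(c')$ are conjugate to $C(c_0)$ for some $c_0\in M$. Each contains a unique conjugate of $c_0$, which lies in $\Gamma_z$. By malnormality, it suffices to conjugate $c_0$ to each of these two elements. We may thus assume $c\in M$.

Now $C_\Pi(c)\le Z$, so every $\sigma$ fixes the path from $o$ to $uo$. If $u\in Z$, put $u_1=1$. Otherwise, exchanging $A,B$ if necessary, write the penultimate vertex of this path as $u_1o_A$, with $u\in u_1Z$. Then $\sigma(u_1)\in u_1A$, so $u_1\in\operatorname{acl}(Az)$ by (Orbit).

In either case $u=u_1\zeta$ with $\zeta\in Z$, and $\zeta c\zeta^{-1}=u_1^{-1}c'u_1\in\operatorname{acl}(Az)$. By Lemma 5.4, we can replace $\zeta$ by an element of $\operatorname{acl}(M,\zeta c\zeta^{-1})$ with the same effect on $c$.

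*Step 4. Every basic imaginary $e\in K$ lies in $\operatorname{dcl}(\Gamma_z)$.*

Represent $e$ by a tuple of objects, with triples $(C_j,C_j',O_j)$ and acting groups $\Lambda_j$. By Step 1, choose nontrivial $c_j\in C_j$ and $c'_j\in C'_j$ whose conjugacy classes lie in $K$. Each is the only element of its centralizer in its class. Let $v$ list these elements together with the objects that are real elements. The conjugacy class of $v$ lies in $K$, so by Step 2 we may assume that $v$ lies in $\Gamma_z$. If there are no triples, we are done.

The objects are now determined by $e$ and $v$, up to conjugation by the common centralizer $C(v)$. This group is trivial or equals every $C_j$ and $C_j'$. Thus the conjugacy class of the pair $(c_j,uc_j'u^{-1})$, for $u\in O_j$, lies in $K$. By Steps 2 and 3, it has a representative
$$(\gamma^{-1}c_j\gamma,\ \delta c_j'\delta^{-1}),\qquad\gamma,\delta\in\Gamma_z.$$
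Then $u_j=\gamma\delta\in\Gamma_z$ lies in $C_jO_jC_j'$.

Let $\Theta\subseteq\prod_j(C_j\times C_j')$ consist of the tuples $(t_j,t_j')_j$ for which the orbits of the $t_ju_jt_j'$, together with $v$, represent $e$. It is a $K$-definable coset. Its subgroup is generated by the $\Lambda_j$, the stabilizers of the $u_j$, and the tuples $(t,t^{-1})_j$ with $t\in C(v)$. A nontrivial stabilizer has the form $\{(t,u_j^{-1}t^{-1}u_j):t\in C_j\}$.

Identify conjugate centralizers by conjugation. These identifications are canonical by malnormality, and $K$-definable. The subgroup becomes a product of images of integer matrices, one for each conjugacy class of centralizers. By Smith normal form, an integer change of coordinates turns $\Theta$ into a product of $K$-definable cosets of groups $C^{[d]}$, with $d\ge0$. Each meets $K$, trivially for $d=0$ and by Step 1 otherwise. This proves Step 4.

Fact 2.5 now gives the proposition. ∎

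## 7. Constructing homomorphisms

From now on, *homomorphism* means a relatively definable homomorphism, over $M$ unless a parameter is displayed. We use the following observation.

**(Inj)** *If $z$ is generic in $H$ over $D\supseteq M$, and $z\in\operatorname{dcl}(D,\chi(z))$, then $\chi$ is injective.*

Indeed, take $n\in\ker\chi$ and $z$ generic over $Dn$. Both $z$ and $nz$ are generic over $D$, and they have the same image. So they are equal.

The next lemma is the standard stabilizer argument of Hrushovski and Ziegler.

**Lemma 7.1.** *Let a torsion-free group $L$ act on a set, with everything definable over $M$. Let $y,z$ be independent generics of $H$. Suppose $v=\ell\cdot v'$, where $v\in K_{yz}$, $\ell\in L\cap K_y$ and $v'\in K_z$. Suppose no nontrivial element of $L(M)$ fixes $v$. Then $v=\chi(yz)\cdot v_0$ for a homomorphism $\chi:H\to L$ and some $v_0\in M^{eq}$.*

*Proof.* Let $H'\le H\times L$ be the stabilizer of $q=\operatorname{tp}(yz,v/M)$. It is type-definable over $M$. Take a copy $(y_1,\ell_1)$ of $(y,\ell)$ independent from $y,z$. Both $(yz,v)$ and $(y_1z,\ell_1v')$ realize $q$ and are independent from $y,y_1$. Hence $(y_1y^{-1},\ell_1\ell^{-1})\in H'$. The projection of $H'$ contains a generic, so it is $H$.

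Suppose $(1,k)\in H'$ with $k\ne1$, and take $(z_1,v_1)\models q$ independent from $k$. All $k^nv_1$ are conjugate over $Mz_1$, so some nontrivial power of $k$ fixes $v_1$. By finite satisfiability, a nontrivial element of $L(M)$ fixes $v_1$, a contradiction. Thus $H'$ is the graph of a homomorphism $\chi$, relatively definable by compactness.

Finally, take $h$ generic over $y,z$. Then $(hyz,\chi(h)v)\models q$, so $v_0=\chi(yz)^{-1}v$ lies in $K_{yz}\cap K_{hyz}=M^{eq}$. ∎

Lemmas 5.3 and 7.1, with $C(c)$ acting on itself, give the following.

**Corollary 7.2.** *Let $z$ be generic in $H$ and $c\in M\setminus\{1\}$. Each element of $K_z\cap C(c)$ equals $\chi(z)m$ for a homomorphism $\chi:H\to C(c)$ and some $m\in M$.*

The symmetry argument in the next proof is due to Sklinos [Sk2, §2].

**Proposition 7.3.** *If $H$ is abelian, it has an injective homomorphism into a finite product of centralizers of elements of $M$.*

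*Proof.* Take $z=xy$ and an adapted pair $A,B$ as in §6. Both $x$ and $y$ are generic over $K_z$. So an automorphism fixing $K_z$ sends $x$ to $y$. By commutativity it sends $y$ to $x$. By uniqueness of adapted pairs, we can arrange that it exchanges $A$ and $B$.

It acts on $\mathcal T$, fixing $o$ and exchanging the two types of neighbours of $o$. Hence it fixes no other vertex. For $f\in\Gamma_z\subseteq\Pi$ it fixes $fo$, so $f\in Z$.

By Lemma 5.4, $\Gamma_z$ is generated by $K_z\cap\mathcal C$. Proposition 6.1 and Corollary 7.2 give $z\in\operatorname{dcl}(M,\chi(z))$ for a finite tuple $\chi$ of homomorphisms to centralizers. Apply (Inj). ∎

Call $x$ *clean* if $K_x\cap\mathcal C\subseteq M$.

**Lemma 7.4.** *If $x,y$ are independent and clean, then the pair $(x,y)$ is clean, and $\Gamma_{x,y}=\Gamma_x*_M\Gamma_y$.*

*Proof.* Cleanliness follows from Lemma 5.3. Since $M$ is $\omega_1$-saturated, the $a$-prime model $A_0$ over $Mx$ is dominated by $x$ over $M$. An element of $(A_0\cap\mathcal C)\setminus M$ would fork with $x$, and so lie in $K_x$ by $U$-rank one. Hence $A_0\cap\mathcal C=M$. Choose such a model $B_0$ for $y$, independent from $A_0$.

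Take a saturated $B\succ B_0$ of size greater than $|M|$, independent from $A_0$. Lemma 5.1 gives $\langle A_0,B\rangle=A_0*_MB$. By Theorem 4.3(c), each $f\in\Gamma_{x,y}$ has a reduced form in $A_0*_MB_0$.

Every $\sigma\in\operatorname{Aut}(B/K_y)$ fixes $f$, so it sends each $B_0$-syllable $v$ into $MvM$. By (Orbit), $v\in\operatorname{acl}(A_0y)\cap B=\Gamma_y$. Symmetrically, the $A_0$-syllables lie in $\Gamma_x$. ∎

The following syllable count is inspired by Kan's description of comultiplications on groups [Ka].

**Proposition 7.5.** *If the generic of $H$ is clean, then $H$ has an injective homomorphism into some $\mathbb M^n$.*

*Proof.* For independent clean $p,q$ and $f\in\Gamma_p*_M\Gamma_q$, let $\ell(f;p,q)$ count the syllables from $\Gamma_q\setminus M$ in a reduced form.

Let $x,y,z$ be independent generics, and let $f\in\Gamma_{xyz}$, where $xyz$ denotes the product. Both $z$ and $yz$ are generic over $K_{xyz}$. So $(xy,z,f)$ and $(x,yz,f)$ have the same type over $M$, and
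$$k:=\ell(f;xy,z)=\ell(f;x,yz).$$
Write $f=u_0v_1u_1\cdots v_ku_k$ in reduced form, with $u_i\in\Gamma_x$ and $v_i\in\Gamma_{yz}\setminus M$.

Count the $\Gamma_z$-syllables of $f$ in $\Gamma_x*_M\Gamma_y*_M\Gamma_z$ in two ways. Since $\Gamma_{xy}\le\Gamma_x*_M\Gamma_y$, there are $k$. Since $\Gamma_{yz}\le\Gamma_y*_M\Gamma_z$, there are $\sum_i\ell(v_i;y,z)$. No $v_i$ lies in $\Gamma_y$, because $yz$ is independent from $y$. So every summand equals one, and
$$v_i=\alpha_iv_i'\beta_i^{-1},\qquad \alpha_i,\beta_i\in\Gamma_y,\quad v_i'\in\Gamma_z.$$

Let $\mathbb M^2$ act on $\mathbb M$ by $(\alpha,\beta)\cdot v=\alpha v\beta^{-1}$. If a nontrivial $(\alpha,\beta)\in M^2$ fixed $v_i$, then $\alpha,\beta$ would be conjugate in $M$. We would get $v_i\in C(\alpha)M$, contradicting cleanliness. So Lemma 7.1 gives $v_i\in\operatorname{dcl}(M,\chi_i(yz))$ for homomorphisms $\chi_i:H\to\mathbb M^2$.

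By Proposition 6.1, $xyz$ is definable over finitely many such $f$. Hence $yz\in\operatorname{dcl}(K_x,\chi(yz))$ for a homomorphism $\chi:H\to\mathbb M^n$. Apply (Inj). ∎

**Lemma 7.6.** *Let $c\in M\setminus\{1\}$. An $M$-definable family of homomorphisms $\chi_y:H\to C(c)$ is constant as $y$ ranges over a complete type over $M$.*

*Proof.* It suffices to compare independent realizations $y,y'$. Take $x$ generic over them. Lemma 5.3 gives $\chi_y(x)=t_1t_2$, with $t_1\in K_x$ and $t_2\in K_y$. By stationarity, $\chi_{y'}(x)=t_1t_2'$ with $t_2'\in K_{y'}$. So the homomorphism $\chi_y\chi_{y'}^{-1}$ takes a value in $K_{y,y'}$ at a generic point. Its image is finite, hence trivial. ∎

## 8. Proof of Theorem A

The conclusion depends only on the type of the parameters defining $G$. So we may assume that they lie in our $\omega_1$-saturated model $M$, and work in $\mathbb M$.

Let $G^0$ be the connected component of $G$. Let $R$ be the intersection of all definable subgroups of $G$ containing the commutators of $G^0$. By the Baldwin–Saxl chain condition, $R$ is type-definable over $M$. It is normal in $G$ and contained in $G^0$.

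*Step 1: $R$ is connected.* Let $R'\le R$ be relatively definable of finite index. Intersecting its conjugates, we may assume that it is normal in $G$. The connected group $G^0$ centralizes the finite group $R/R'$. So, for $h\in G^0$, the map $g\mapsto[g,h]R'$ is multiplicative on $G^0$ with finite image. It is therefore trivial, and $R'=R$.

*Step 2: every homomorphism $\chi:R\to C(c)$, with $c\in M\setminus\{1\}$, is trivial.* By Lemma 7.6, the map $x\mapsto\chi(gxg^{-1})$ is the same for all generic $g\in G^0$. So $\chi$ is invariant under conjugation by $G^0$.

It follows that $\chi([g,h])$ is multiplicative in each of $g,h\in G^0$. By Lemma 7.6 again, it is the same function of $g$ for all generic $h$. Every element of $G^0$ is a quotient of two generics, so $\chi$ kills all commutators. Hence $\chi$ is trivial.

*Step 3: $R$ is definably isomorphic to some $\mathbb M^k$.* By Step 2 and Corollary 7.2, the generic of $R$ is clean. Proposition 7.5 embeds $R$ in a power $\mathbb M^k$. Discard coordinates until none can be removed without losing injectivity.

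Each coordinate projection is nontrivial. If one were abelian, it would lie in a centralizer defined over $M$, contradicting Step 2. So each is onto, by Fact 2.1(d).

By minimality, $R$ meets each factor in a nontrivial normal subgroup of that factor. This subgroup is nonabelian by malnormality, so it is the whole factor. Thus $R\cong\mathbb M^k$. By compactness, $R$ and the isomorphism are definable.

*Step 4: definable automorphisms of $\mathbb M$ are inner.* By transfer, it suffices to consider a definable automorphism $\phi$ of $F$. By Fact 2.1(c), its formula defines an automorphism of $F*\langle x,y\rangle$, with $\phi(x)=w(x)\in F*\langle x\rangle$. Applying automorphisms that fix $F$ gives $\phi(y)=w(y)$ and $\phi(xy)=w(xy)$. Hence
$$w(xy)=w(x)w(y).$$
On the right, all letters $x^{\pm1}$ precede all letters $y^{\pm1}$. So the reduced word $w$ contains exactly one letter $x^{\pm1}$, with positive exponent. The identity then forces $w=fxf^{-1}$ with $f\in F$. For $a\in F$ we likewise have $\phi(ax)=w(ax)$, so $\phi(a)=faf^{-1}$.

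*Step 5: conclusion.* The factors of $R\cong\mathbb M^k$ are its minimal nontrivial definable normal subgroups. So $G$ permutes them, and $G^0$ preserves each. By Step 4, $G^0$ acts on $R$ by inner automorphisms. Since $R$ has trivial centre,
$$G^0=R\times C_{G^0}(R).$$
The second factor is isomorphic to $G^0/R$, so it is connected and abelian. By Proposition 7.3, it embeds in a finite product $\prod_iC(c_i)$.

By compactness, the resulting embedding of $G^0$ extends to a definable subgroup $G_1\le G$ of finite index. Its image is $\mathbb M^k\times D$ for a definable subgroup $D\le\prod_iC(c_i)$.

Again discard coordinates until none can be removed without losing injectivity on $D$. Then $D$ meets each remaining $C(c_i)$ in a nontrivial definable subgroup. This subgroup has finite index, since centralizers are torsion-free of $U$-rank one. So $D$ contains $\prod_iC(c_i)^{[d]}$ with finite index, for some $d\ge1$.

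The $d$-th power map is a definable isomorphism from $C(c_i)$ to $C(c_i)^{[d]}$. The preimage of $\mathbb M^k\times\prod_iC(c_i)^{[d]}$ in $G_1$ is therefore the required subgroup. ∎
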